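\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}[section]
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mL}{{\mathcal L}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\mO}{{\mathcal O}}
\newcommand{\mR}{{\mathcal R}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Qbar}{\overline{\bQ}}
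\newcommand{\ho}{\mathbin{\hat\otimes}}
\newcommand{\End}{\on{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\Gal}{\on{Gal}}
\newcommand{\Lie}{\on{Lie}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\rk}{\on{rk}}
\newcommand{\ev}{\on{ev}}

\title{Arithmetic local systems in families and points of bounded height}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $X\to B$ be a smooth family of varieties over $\Qbar$. Consider the absolutely irreducible arithmetic $p$-adic local systems of given rank and coefficient field on the fibers over all points of bounded height, with no bound on the degree. We prove that they lie in finitely many algebraic families. Thus the non-abelian Tate locus is algebraic at bounded height. For the proof we extend the Higgs field and the Sen operator of a $p$-adic local system to non-linear actions of the fundamental group on affinoid spaces, and we turn the degeneration of the resulting vector fields into a lower bound for heights. We also obtain a Zilber--Pink inequality at bounded height for the stalks of an arbitrary $p$-adic local system.
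\end{abstract}
\tableofcontents

\section{Introduction}
We state the applications first. Fix a finite extension $E$ of $\bQ_p$. An \'etale $E$-local system on a variety over $\Qbar$ is called \emph{arithmetic} if it descends to a model of the variety over some number field.

\begin{thm}\label{T: main}
Let $X\to B$ be a smooth surjective morphism of quasi-projective varieties over $\Qbar$ with connected fibers, and let $h$ be a Weil height on $B$. Fix an integer $r\geq 1$ and a real number $H$. Then there are a variety $B'$, possibly disconnected, a quasi-finite morphism $B'\to B$, and an arithmetic $E$-local system $\bL$ on $X\times_BB'$ with the following property. If $b\in B(\Qbar)$ and $h(b)\leq H$, then every absolutely irreducible arithmetic $E$-local system of rank $r$ on $X_b$ is the restriction of $\bL$ to the fiber over some point of $B'$ above $b$.
\end{thm}

The degree of $b$ is not bounded, and the local systems are not assumed to come from geometry.

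\begin{rmk}
By a theorem of Petrov \cite{Pe}, the relative Fontaine--Mazur conjecture of Liu and Zhu \cite[Remark 1.1]{LZ} predicts that every irreducible arithmetic local system is of geometric origin. Arithmetic local systems are in this sense the Tate classes of non-abelian cohomology. The points $b$ at which a new one appears form the \emph{non-abelian Tate locus} of the family. Its counterpart in Hodge theory was introduced by Simpson, who conjectured that it is algebraic \cite[\S12]{Si}; see \cite{ET} for progress on that conjecture. When $B$ is a point, Theorem \ref{T: main} is the finiteness theorem of Litt \cite{Li}, itself a $p$-adic analogue of a theorem of Deligne \cite{De2}. This is the closest earlier result that we know.
\end{rmk}

\begin{rmk}
We do not prove the conjecture of Liu and Zhu, and we do not know whether the bound on the height can be removed from Theorem \ref{T: main}. Our proof is not effective. Characters of finite order show that $E$ cannot be replaced by $\Qbar_p$.
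\end{rmk}

For example, for all but finitely many roots of unity $\zeta$, every absolutely irreducible arithmetic $E$-local system of rank $r$ on $\bP^1-\{0,1,\infty,\zeta\}$ has finite orbit under the mapping class group. In higher genus, Landesman and Litt \cite{LL} showed that arithmetic local systems of low rank on the \emph{generic} curve have finite monodromy. Our result carries this over to curves defined over number fields.

\begin{cor}\label{C: curves}
Let $2g-2+n>0$ and $r<\sqrt{g+1}$. For every $H$ there is a dense open subset of $\mM_{g,n}$ with the following property. On the punctured curve attached to any of its $\Qbar$-points of height at most $H$, every semisimple arithmetic $E$-local system of rank $r$ has finite monodromy, and so is of geometric origin.
\end{cor}

The method also applies to local systems on the base. We say that a $\bQ_p$-representation of the Galois group of a $p$-adic field \emph{satisfies} $(\mathrm S_d)$ if its Sen operator $\Theta$ satisfies
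\[
\Theta^2=\Theta,\qquad \on{rank}\Theta\leq d .
\]
Here $\Theta=1$ on $\bQ_p(1)$. So the condition says that the representation is Hodge--Tate with weights $0$ and $1$, the latter occurring at most $d$ times.

\begin{thm}\label{T: ZP}
Let $B$ be a smooth geometrically connected variety of dimension $d$ over a number field $F$, with a $\bZ_p$-local system. Let $\fg$ be the Lie algebra of the image of $\pi_1(B)$, and for a closed point $b$ let $\fg_b\subset\fg$ be that of the image of $\Gal(\overline F/F(b))$. Let $(b_i)$ be a generic sequence of closed points of bounded height. Then, for a proportion tending to $1$ of the embeddings $F(b_i)\to\Qbar_p$, the Sen operator of $\fg/\fg_{b_i}$ has only the eigenvalues $0$ and $1$, and $1$ has multiplicity at most $d$.
\end{thm}

\begin{rmk}
For a family of mixed motives, the number of positive weights of $\fg/\fg_b$ is the number of conditions that the extra Tate classes at $b$ impose on the Hodge filtration. The Zilber--Pink philosophy predicts that it is at most $d$ outside a proper closed subset of $B$. Theorem \ref{T: ZP} gives this inequality at bounded height, for almost all embeddings. It is sharp, since for the Kummer local system on $\mathbb G_m^d$ and a torsion point $b$ one has $\fg/\fg_b=\bQ_p(1)^d$. One may compare it with the theorem of Cadoret and Tamagawa \cite{CT}, where $B$ is a curve and the degree is bounded in place of the height.
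\end{rmk}

All of these results come from one theorem on non-linear local systems. Call a representation $\rho$ of a profinite group $G$ on a $\bQ_p$-Banach space \emph{small} if it is continuous for the operator norm and $\|\rho(g)-1\|\leq|p|^2$ for all $g$. The second condition can always be achieved by shrinking $G$.

\begin{dfn}
Let $B$ be a smooth geometrically connected variety over a number field $F$. An \emph{affinoid local system} on $B$ consists of a connected pro-finite \'etale Galois cover $\tilde B\to B$, with group $G$, and a small action of $G$ by algebra automorphisms on a $\bQ_p$-affinoid algebra $R$. We write $M=\on{Sp}R$.

A point $y\in\tilde B(\overline F)$ above a closed point $b$ defines a homomorphism $\iota_y:G_b=\Gal(\overline F/F(b))\to G$. A \emph{Tate point} above $b$ is a pair $(y,x)$ where $x\in M(\bQ_p)$ has finite orbit under $\iota_y(G_b)$.
\end{dfn}

The group $G$ need not be a $p$-adic Lie group. In the main example $M$ is a piece of the character variety of a fiber of $X\to B$, on which $\pi_1(B)$ acts by isomonodromy. For $x\in M(\bQ_p)$ with maximal ideal $\fm_x$, put
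\[
I_x=\bigcap_{g\in G}g\fm_x,\qquad T_x=\big(\fm_x/(\fm_x^2+I_x)\big)^\vee .
\]
So $T_x$ is the tangent space at $x$ of the Zariski closure of the orbit $Gx$. If $(y,x)$ is a Tate point, then $x$ is in fact fixed by $G_b$ (Lemma \ref{L: flow}), and $T_x$ is a Galois representation.

\begin{thm}\label{T: general}
Let $B$ have dimension $d\geq1$, and let $(y_i,x_i)$ be Tate points of an affinoid local system on $B$, lying above a generic sequence $(b_i)$ of bounded height. Then the proportion of embeddings $F(b_i)\to\Qbar_p$ at which $T_{x_i}$ satisfies $(\mathrm S_d)$ tends to $1$.
\end{thm}

On a character variety $T_x$ is a subspace of $H^1(X_{\bar b},\End\bL)$, which has positive Frobenius weights. This is incompatible with $(\mathrm S_d)$ at most embeddings unless $T_x=0$, and then the orbit of $x$ is finite. Theorem \ref{T: main} follows.

Here is the idea of the proof of Theorem \ref{T: general}. Over a perfectoid cover of a large affinoid in $B$ we construct $d+1$ vector fields on $M$. In the linear case, $d$ of them are the components of the Higgs field of \cite{LZ}, and the last is the arithmetic Sen operator. If $(\mathrm S_d)$ fails at a Tate point, then the span of these vector fields is smaller at $x$ than elsewhere on the orbit of $x$. Taking minors and passing to a limit, we find analytic functions on the cover that are very small at many Galois conjugates of $y_i$, but not at most Shilov points. We approximate them at a finite level and use them to perturb an adelic metric. Zhang's inequality then contradicts the bound on the height.

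\begin{rmk}
The construction of the vector fields follows the method of Sen \cite{Sen}, in the form given in \cite{Br,BC}. Relative Sen operators for linear coefficients are studied in \cite{Sh,He}, and for Banach coefficients in \cite{Pan,RC}, where they also appear as differential operators. We need the arithmetic and geometric directions together, so we include proofs. The use of affinoids of pseudocharacters, of $p$-adic interpolation of iterates (cf.\ \cite{Po}) and of weights on $H^1$ is taken from \cite{Li}. The approximation of functions on a perfectoid tower at finite level is modelled on \cite{Sch3}. The principle that a $p$-adic constraint on Galois conjugates forces a large height goes back at least to \cite{BZ}.
\end{rmk}

The sections run from the local theory to the applications. Section \ref{S: Sen} constructs the vector fields, Section \ref{S: height} proves Theorem \ref{T: general}, and Section \ref{S: app} deduces the other statements.

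\medskip
\noindent\textbf{Notations and conventions.} The letter $k$ stands for a finite extension of $\bQ_p$, with $|p|=1/p$, and $C$ for the completion of $\bar k$. We put $k_m=k(\mu_{p^m})$, write $K$ for the completion of $k_\infty=\bigcup k_m$, and write $\chi$ for the cyclotomic character. Unlabelled completed tensor products are over $\bQ_p$, and $\End$ and $\Hom$ of Banach spaces refer to bounded maps. We use freely that a $\bQ_p$-Banach space has an orthonormal basis for an equivalent norm, and that ideals of affinoid algebras are closed. Points $z$ of analytic spaces are Berkovich points, with completed residue fields $\mH(z)$. As in \cite{LZ}, a toric chart is a map to $\bT^d=\on{Sp}k\langle T_1^{\pm1},\dots,T_d^{\pm1}\rangle$ composed of rational localizations and finite \'etale maps.

Varieties are quasi-projective, and heights are absolute logarithmic Weil heights for some projective embedding. Boundedness of the height is preserved by morphisms and by lifting along quasi-finite morphisms. A sequence of points of an irreducible variety is \emph{generic} if each proper closed subset contains only finitely many of its terms. Every Zariski dense set of $\Qbar$-points contains a generic sequence.

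\section{Sen theory for affinoid local systems}\label{S: Sen}
This section is local. Its result describes what happens to the Sen vector fields at a point of $M$ fixed by a Galois group.

\subsection{Statement of the theorem}
Let $U=\on{Sp}A$ be an affinoid over $k$ with a toric chart. Let $A_m$ be obtained from $A\otimes_kk_m$ by adjoining $T_1^{1/p^m},\dots,T_d^{1/p^m}$, and let $\hat A_\infty$ be the completion of $\bigcup A_m$ for the spectral norm. This tower is a torsor under
\[
\Ga=\bZ_p(1)^d\rtimes\Gal(k_\infty/k).
\]
After choosing a basis of $\bZ_p(1)$, we write elements of $\Ga$ as pairs $(c,a)\in\bZ_p^d\times\bZ_p^\times$, with $(c,a)(c',a')=(c+ac',aa')$. Then $\Lie\Ga$ has a basis $\xi_0,\xi_1,\dots,\xi_d$, where $\xi_0$ is the cyclotomic direction. The elements $\xi_1,\dots,\xi_d$ commute, and $[\xi_0,\xi_i]=\xi_i$ for $i\geq1$.

Let $G$ be a profinite group and let $\tilde U\to U$ be a pro-finite \'etale $G$-torsor, possibly disconnected. Let $S$ be the spectral completion of the ring of functions on the fiber product of $\tilde U$ with the toric tower. It is a perfectoid algebra with an isometric action of $G\times\Ga$, and $S^G=\hat A_\infty$ \cite[\S4]{Sch2}. The group $G\times\Ga$ acts on the right on the Berkovich spectrum $\mM(S)$, transitively on each fiber over $U$. Suppose that $y:S\to C$ is a continuous $k$-algebra map lying over a classical point with residue field $k'\subset\bar k$. Then the formula
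\[
\gamma\circ y=y\circ(\iota_y(\gamma),\kappa_y(\gamma))
\]
defines a homomorphism $(\iota_y,\kappa_y):\Gal(\bar k/k')\to G\times\Ga$.

Let $R$ be a $\bQ_p$-affinoid algebra with a small action of $G$, and let $M=\on{Sp}R$. We will construct a homomorphism of Lie algebras
\[
\varphi:\Lie\Ga\to\End(R)\ho S
\]
whose values act on $R\ho S$ by derivations. For a point $y$ of $S$, let $\varphi_y$ be its specialization. For $x\in M(\bQ_p)$, let $\rk(y,x)$ be the dimension of the span of the tangent vectors $\ev_x\circ\varphi_y(\xi_a):R\to\mH(y)$, $0\le a\le d$.

Choose affinoid generators $f_1,\dots,f_n$ of $R$, and let $\Phi_j$ be the tuple of all $j\times j$ minors of the matrix $(\varphi(\xi_a)f_l)_{a,l}$ over $R\ho S$. Thus $\rk(y,x)<j$ if and only if $\Phi_j$ vanishes at $(y,x)$. Let $J_j(y)$ be the smallest ideal $J\subset R$ such that the entries of $\Phi_j(y)$ lie in $J\ho\mH(y)$. It is generated by the coordinates of these entries in an orthonormal basis of $\mH(y)$. By the chain rule, it does not depend on the generators.

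\begin{thm}\label{T: Sen}
There is a homomorphism $\varphi$ as above with the following properties.
\begin{enumerate}
\item[(i)] For $(g,\sigma)\in G\times\Ga$ we have $\rk(y\cdot(g,\sigma),x)=\rk(y,gx)$ and $J_j(y\cdot(g,\sigma))=g^{-1}J_j(y)$.
\item[(ii)] Let $y\in\mM(S)$ lie over a point $z$ for which $A\to\mH(z)$ is injective, and put $J=\sum_{g\in G}gJ_j(y)$. Then the entries of $\Phi_j$ lie in $J\ho S$.
\item[(iii)] Let $y:S\to C$ lie over a classical point, and let $x\in M(\bQ_p)$ be fixed by the image of $\iota_y$. Then $\rk(y,x)\leq d$. If the Galois representation $T_x$ does not satisfy $(\mathrm S_d)$, then $\rk(y,gx)>\rk(y,x)$ for some $g\in G$.
\end{enumerate}
\end{thm}

\subsection{Preliminaries}
\begin{lem}\label{L: flow}
In a small representation, a closed subspace that is stable under $g^n$ for some $n\geq1$ is stable under $g$.
\end{lem}
\begin{proof}
It is stable under $\log\rho(g)=\frac1n\log\rho(g^n)$, and $\rho(g)=\exp\log\rho(g)$.
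\end{proof}

By \cite[Lemma 4.5]{Sch2}, there is an isomorphism of Banach algebras
\[
\hat A_\infty\simeq\widehat{\bigoplus_\alpha}\,(A\ho_kK)\,T^\alpha,\qquad \alpha\in(\bZ[1/p]\cap[0,1))^d .
\]
We give $\hat A_\infty$ the maximum of the tensor product norms of the coefficients. This norm is submultiplicative, $\Ga$-invariant and equivalent to the spectral norm.

Let $m$ be large, and let $\Ga_m\subset\Ga$ be the open normal subgroup fixing $A_m$. It is topologically generated by $\sigma_i=\exp(p^m\xi_i)$ for $1\leq i\leq d$ and a generator $\sigma_{d+1}$ of $\Gal(k_\infty/k_m)$. Consider the $\Ga$-stable subalgebras
\[
\hat A_\infty=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_d\supset\Lambda_{d+1}=A_m,
\]
where for $i\leq d$ the algebra $\Lambda_i$ is the part with $\alpha_1,\dots,\alpha_i\in p^{-m}\bZ$. The element $\sigma_i$ acts trivially on $\Lambda_i$. There is a $\sigma_i$-stable decomposition of $\Lambda_i$-modules
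\begin{equation}\label{E: decomp}
\Lambda_{i-1}=\Lambda_i\oplus N_i\qquad(1\leq i\leq d+1)
\end{equation}
such that $\sigma_i-1$ is invertible on $N_i$. Its inverse and the two projections have norm at most a constant $c_0$ independent of $m$. For $i\leq d$ this holds because $\sigma_i$ multiplies each remaining monomial by a nontrivial $p$-power root of unity. For $i=d+1$ it follows from Tate's normalized traces on $K$ (\cite[\S3.1]{Ta}, \cite[Proposition 4.1.1]{BC}).

\begin{lem}\label{L: rigid}
Let $W$ be a $\bQ_p$-Banach space.
\begin{enumerate}
\item[(i)] Let $w\in W\ho\Lambda_{i-1}$ satisfy $\sigma_i(w)=\beta w$, where $\beta\in\End(W)\ho\Lambda_i$ and $\|\beta-1\|<c_0^{-1}$. Then $w\in W\ho\Lambda_i$.
\item[(ii)] Let $w\in W\ho\hat A_\infty$ satisfy $\sigma(w)=\beta_\sigma w$ for $\sigma\in\Ga$ near $1$, where $\beta_\sigma\in\End(W)\ho A_{m_0}$ tends to $1$ in norm as $\sigma\to1$. Then $w\in W\ho A_m$ for some $m$.
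\end{enumerate}
\end{lem}
\begin{proof}
In (i), the component $w''$ of $w$ in $W\ho N_i$ satisfies $(\sigma_i-1)w''=(\beta-1)w''$. So $\|w''\|\leq c_0\|\beta-1\|\,\|w''\|$, and $w''=0$. For (ii), take $m$ large and apply (i) for $i=1,\dots,d+1$.
\end{proof}

The following proposition is proved in \S\ref{SS: frames}. In its formulas, $G\times\Ga$ acts on $\End(V)\ho S$ through $S$ only.

\begin{prop}\label{P: frame}
Let $(V,\rho)$ be a small representation of $G$. There are an integer $m$, a continuous homomorphism $\tau:\Ga_m\to(\End(V)\ho A_m)^\times$ and an element $u\in(\End(V)\ho S)^\times$ such that
\[
g(u)=\rho(g)^{-1}u\quad(g\in G),\qquad \sigma(u)=u\,\tau(\sigma)\quad(\sigma\in\Ga_m).
\]
\end{prop}

We call such a $u$ a \emph{frame} of $V$.

\subsection{Proof of Theorem \ref{T: Sen}}
Let $u$ be a frame of $V$. Near the identity, $\tau$ has the form
\begin{equation}\label{E: tau}
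\tau(c,a)=\exp\Big(\sum_{i=1}^dc_i\,d\tau(\xi_i)\Big)\exp\big(\log a\cdot d\tau(\xi_0)\big)
\end{equation}
for a homomorphism of Lie algebras $d\tau$, as one sees by taking logarithms of the images of the generators. Put
\[
\varphi_V(\xi)=u\,d\tau(\xi)\,u^{-1}\in\End(V)\ho S.
\]

This is functorial in $V$. Indeed, let $f:V\to V'$ be a bounded $G$-equivariant map, and let $u'$ be a frame of $V'$. The element $w=u'^{-1}fu$ is $G$-invariant, so it lies in $\Hom(V,V')\ho\hat A_\infty$. It satisfies $\sigma(w)=\tau'(\sigma)^{-1}w\tau(\sigma)$. By Lemma \ref{L: rigid}(ii) it is fixed by an open subgroup of $\Ga$. Therefore $d\tau'(\xi)w=w\,d\tau(\xi)$, that is, $\varphi_{V'}(\xi)f=f\varphi_V(\xi)$. In particular $\varphi_V$ is independent of the frame.

The tensor product of two frames is a frame of the completed tensor product. So functoriality for the multiplication map $R\ho R\to R$ shows that the values of $\varphi:=\varphi_R$ are derivations.

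If $u$ is a frame and $\sigma\in\Ga$, then $\sigma(u)$ is a frame, with homomorphism $\sigma'\mapsto\sigma(\tau(\sigma^{-1}\sigma'\sigma))$. Together with the definition of a frame, this gives
\begin{equation}\label{E: equiv}
g(\varphi_V(\xi))=\rho(g)^{-1}\varphi_V(\xi)\rho(g),\qquad\sigma(\varphi_V(\xi))=\varphi_V(\Ad(\sigma)\xi).
\end{equation}
Since $\ev_{gx}=\ev_x\circ\rho(g)^{-1}$, Part (i) follows.

\medskip
We turn to Part (ii). Let $V$ be the space of bounded $j$-linear maps $R^j\to R/J$. It is a small representation of $G$; choose a frame $u$ for it. For a subset $I\subset\{0,\dots,d\}$ with $j$ elements, define $\omega_I\in V\ho S$ by
\[
\omega_I(e_1,\dots,e_j)=\det\big(\varphi(\xi_a)e_l\big)_{a\in I,\,1\leq l\leq j}\bmod J .
\]
By \eqref{E: equiv}, the tuple $w=(u^{-1}\omega_I)_I$ is $G$-invariant. An element $\sigma\in\Ga_m$ acts on it through $\tau(\sigma)^{-1}$ and the matrix of $\bigwedge^j\Ad(\sigma)$. By Lemma \ref{L: rigid}(ii), the entries of $w$ lie in $V\ho A_m$ for large $m$. By (i) and the definition of $J$, they vanish at every point above $z$. But $A_m$ is finite free over $A$, so the map $A_m\to A_m\otimes_A\mH(z)=\prod_{z'\mapsto z}\mH(z')$ is injective. Hence $w=0$, which proves (ii).

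\medskip
For Part (iii), we compare $\varphi_y$ with the usual Sen operator.

\begin{lem}\label{L: classical}
Let $y:S\to C$ lie over a classical point with residue field $k'$. There is an element $\xi_y\in\xi_0+\sum_{i\geq1}C\xi_i$ with the following property. Let $V$ be a small representation of $G$, let $W$ be a finite-dimensional representation of $\Gal(\bar k/k')$, and let $f:V\to W$ be bounded and equivariant with respect to $\iota_y$. Then $f\circ\varphi_{V,y}(\xi_y)=\Theta_W\circ f$.
\end{lem}
\begin{proof}
Write $\kappa_y(\gamma)=(c(\gamma),\chi(\gamma))$. Since $H^1(k',C(1))=0$ \cite{Ta}, there is $q\in C^d$ with $c(\gamma)=\chi(\gamma)\gamma(q)-q$. Put $\xi_y=\xi_0+\sum q_i\xi_i$.

Let $u_y$ and $\tau_y$ be the specializations of a frame of $V$. Then $d\tau_y$ is defined over a finite extension of $k$. Formula \eqref{E: tau} extends $\tau_y$ to a homomorphism on a small open subgroup of $C^d\rtimes C^\times$. Write $q=q'+q''$, with $q'\in\bar k^d$ and with $(q'',1)$ in this subgroup. For $\gamma$ in a small open subgroup of $\Gal(\bar k/k')$ we have
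\[
(q'',1)\,\kappa_y(\gamma)\,(-\gamma(q''),1)=\big((\chi(\gamma)-1)q',\chi(\gamma)\big)=\exp\Big(\log\chi(\gamma)\cdot\big(\xi_0+\textstyle\sum q'_i\xi_i\big)\Big).
\]
Put $u'=u_y\tau_y(-q'',1)$ and $\Xi=d\tau_y(\xi_0+\sum q_i'\xi_i)$. Then $\Xi$ is defined over a finite extension of $k$, and for such $\gamma$,
\[
\rho(\iota_y(\gamma))\,\gamma(u')=u'\exp(\log\chi(\gamma)\cdot\Xi),\qquad u'\,\Xi\,u'^{-1}=\varphi_{V,y}(\xi_y).
\]
By \cite{Sen}, there are $u_W\in\on{GL}(W\otimes C)$ and an endomorphism $\Xi_W$, defined over a finite extension, that satisfy the first of these equations for $W$, and $\Theta_W=u_W\Xi_Wu_W^{-1}$. So $w=u_W^{-1}fu'\in\Hom(V,W)\ho C$ satisfies
\[
\gamma(w)=\exp(-\log\chi(\gamma)\cdot\Xi_W)\,w\,\exp(\log\chi(\gamma)\cdot\Xi)
\]
on some open subgroup $\Gal(\bar k/k'')$. By the Ax--Sen--Tate theorem, $w$ is defined over the completion of $k''_\infty$. By Lemma \ref{L: rigid}(ii) for $A=k''$ and $d=0$, it is fixed by an open subgroup. Hence $\Xi_Ww=w\,\Xi$, which is the assertion.
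\end{proof}

Let $y$ and $x$ be as in (iii). By functoriality we may replace $R$ by $R/I_x$. This changes neither $T_x$ nor the numbers $\rk(y,gx)$. Now $T_x^\vee=\fm_x/\fm_x^2$. Moreover an element of $R_C=R\ho C$ that vanishes on $Gx$ is zero, as one sees in an orthonormal basis of $C$.

Let $\fm=\fm_xR_C$. Put $D_0=\varphi_y(\xi_y)$ and $D_a=\varphi_y(\xi_a)$ for $1\leq a\leq d$. Apply Lemma \ref{L: classical} to $R\to R/\fm_x^2=\bQ_p\oplus T_x^\vee$. It shows that $D_0(R_C)\subset\fm$, and that $D_0$ induces the Sen operator of $T_x^\vee$ on $\fm/\fm^2$. So the Sen operator of $T_x$ is $\Theta(t)=-t\circ D_0$. It also shows that $\rk(y,x)$ is the dimension $s$ of the span $\Sigma$ of the vectors $t_a=\ev_x\circ D_a\in T_x\otimes C$, $1\le a\le d$. In particular $s\leq d$. Evaluating $[D_0,D_a]=D_a$ at $x$ gives $\Theta(t_a)=t_a$.

Suppose that $\rk(y,gx)\leq s$ for all $g\in G$. We may assume that $t_1,\dots,t_s$ is a basis of $\Sigma$. Choose $e_1,\dots,e_s\in\fm$ dual to it, and let $e_0\in\fm$ be any element annihilated by $\Sigma$. The determinant $\det(D_ae_l)_{0\leq a,l\leq s}$ vanishes on $Gx$, so it is zero. The entries of its row $0$ and of its column $0$ lie in $\fm$, and the remaining block is the identity modulo $\fm$. So the determinant is congruent to $D_0e_0$ modulo $\fm^2$. Hence $D_0e_0\in\fm^2$ for every such $e_0$, which says that the image of $\Theta$ lies in $\Sigma$. As $\Theta$ is the identity on $\Sigma$, the representation $T_x$ satisfies $(\mathrm S_d)$. This proves (iii).

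\subsection{Proof of Proposition \ref{P: frame}}\label{SS: frames}
We first descend along $G$. Let $g\mapsto\beta_g$ be a continuous cocycle with values in $(\End(V)\ho S)^\times$ such that $\|\beta_g-1\|\leq|p|^a$, where $a\geq2$. Choose an open normal subgroup $G'$ on which $\|\beta_g-1\|\leq|p|^{a+1}$. By almost purity \cite[Theorem 7.9]{Sch1}, there is $s\in S^{G'}$ with $\|s\|\leq|p|^{-1/2}$ and $\sum g(s)=1$, the sum being over representatives of $G/G'$. Then $w=\sum\beta_g\,g(s)$ satisfies
\[
\|w-1\|\leq|p|^{a-1/2},\qquad\|w^{-1}\beta_g\,g(w)-1\|\leq|p|^{a+1/2}\quad(g\in G).
\]
Starting from $\beta_g=\rho(g)$ and iterating, we obtain a unit $u$ with $\rho(g)g(u)=u$. Then $\tau_\sigma=u^{-1}\sigma(u)$ is a continuous cocycle on $\Ga$ with values in $\End(V)\ho\hat A_\infty$. Given $\varepsilon>0$, small in terms of $c_0$ and $d$, choose $m$ such that $\|\tau_\sigma-1\|\leq\varepsilon$ and $|\chi(\sigma)-1|\leq\varepsilon$ on $\Ga_m$.

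Write $\Lambda_i^V=\End(V)\ho\Lambda_i$. Assume that $\tau_\sigma\in\Lambda^V_{i-1}$ for all $\sigma\in\Ga_m$, where $1\leq i\leq d+1$. We will multiply $u$ on the right by a unit of $\Lambda_{i-1}^V$ so that all $\tau_\sigma$ lie in $\Lambda_i^V$, at the cost of replacing $\varepsilon$ by $c_0^2\varepsilon$.

Decompose $\tau_{\sigma_i}=1+a'+a''$ according to \eqref{E: decomp}, and put $w=1+(1-\sigma_i)^{-1}a''$. Then
\[
w^{-1}\tau_{\sigma_i}\sigma_i(w)=1+a'+O(\varepsilon\|a''\|),
\]
where the implied constant depends only on $c_0$. Repeating this substitution, we obtain a convergent product $w_\infty$ with $\|w_\infty-1\|\leq c_0^2\varepsilon$. After replacing $u$ by $uw_\infty$ we have $\tau_{\sigma_i}\in\Lambda_i^V$.

Suppose that $i\leq d$. For $\sigma\in\Ga_m$ we have $\sigma_i\sigma=\sigma\sigma_i^e$ with $e=\chi(\sigma)^{-1}$. So the cocycle relation gives
\[
\sigma_i(\tau_\sigma)=\tau_{\sigma_i}^{-1}\,\tau_\sigma\,\sigma(\tau_{\sigma_i}^e),
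\]
and $\tau_\sigma\in\Lambda_i^V$ by Lemma \ref{L: rigid}(i). Suppose that $i=d+1$. For $l\leq d$ the element $\sigma_l$ acts trivially on $\Lambda_d$, so the cocycle relation gives
\[
\sigma_{d+1}(\log\tau_{\sigma_l})=\chi(\sigma_{d+1})\,\tau_{\sigma_{d+1}}^{-1}(\log\tau_{\sigma_l})\,\tau_{\sigma_{d+1}}.
\]
By the same lemma, $\log\tau_{\sigma_l}$ and hence $\tau_{\sigma_l}$ lie in $\Lambda_{d+1}^V$.

After these $d+1$ steps the cocycle takes values in $\End(V)\ho A_m$. Since $\Ga_m$ acts trivially on this ring, the cocycle is a homomorphism. This completes the proof.

\section{Tate points of bounded height}\label{S: height}
Let $F$ be a number field, let $v$ be a place above $p$, and put $k=F_v$ and $n_v=[k:\bQ_p]/[F:\bQ]$. By the \emph{conjugates} of a closed point of an $F$-variety we mean the $\bar k$-points above it.

\subsection{A height inequality}
Let $Y$ be a normal integral $F$-variety and let $\pi:Y\to\bA^d_F$ be finite and surjective, with $d\geq1$. For $r\in|k^\times|$, let $Y(r)\subset Y_k^{\on{an}}$ be the affinoid on which all coordinates of $\pi$ have absolute value at most $r$.

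Let $\overline Y$ be the normalization of $\bP^d$ in $Y$, and let $\mL$ be the pullback of $\mO(1)$. Let $\overline\mL_0$ be $\mL$ with the pullback $\|\cdot\|_0$ of the standard adelic metric, given by the maximum of the coordinates. It is semipositive, its height function is $h\circ\pi$, and $\overline\mL_0^{d+1}=0$. Let
\[
\mu_Y=c_1(\overline\mL_0)_v^d/\deg\mL
\]
be the associated probability measure on $\overline Y_k^{\on{an}}$ \cite{CL}. It is supported on the finite set of points above the Gauss point of the unit polydisc, and it is invariant under the automorphisms of $Y$ over $\bA^d$.

The point of the next proposition is that $r$ and $N$ do not depend on $Y$.

\begin{prop}\label{P: height}
Let $H\geq0$ and $0<\delta<1$. There are $r>1$ in $|k^\times|$ and $N>1$, depending only on $d,H,\delta,F,v$, such that the following situation does not occur for any $Y\to\bA^d$ as above and any $0<c<1$. There are a tuple $Q=(Q_1,\dots,Q_s)$ of analytic functions on $Y(r)$ with $|Q|:=\max|Q_a|\leq1$, and a generic sequence $(y_i)$ of closed points of $Y$ with $h(\pi(y_i))\leq H$, such that
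\begin{enumerate}
\item[(a)] $\mu_Y\{|Q|\geq c\}\geq1-\delta/4$;
\item[(b)] for each $i$, a proportion at least $\delta$ of the conjugates of $y_i$ lie in $Y(1)$ and satisfy $|Q|\leq c^{2N}$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $t=\delta/4d$. Choose $N>1$ with $n_vt(\delta N/2-1)>H$, and choose $r>e^N$. Suppose that $Y$, $c$, $Q$ and $(y_i)$ exist.

We identify sections of $\mL^n$ with functions on $Y$. Choose generators $g_1,\dots,g_q$ of $\mO(Y)$ as a module over $\mO(\bA^d)$; they are sections of some $\mL^{n_0}$. The affinoid $Y(r)$ is reduced. So by the open mapping theorem, a function $f$ on $Y(r)$ with $|f|\leq1$ is a linear combination of the $g_j$, whose coefficients are power series bounded on the polydisc of radius $r$ by a constant independent of $f$. Truncating these series in degree $n-n_0$, we get $f^{[n]}\in H^0(\overline Y_k,\mL^n)$ with
\[
|f-f^{[n]}|\leq c_Yr^{-n}\quad\text{on }Y(1),
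\]
where $c_Y$ is independent of $f$ and $n$.

Put $l=\lfloor n/\log(1/c)\rfloor$, so that $c^l\geq e^{-n}$. Fix $n$ so large that both $c_Yr^{-n}$ and $c^{2Nl}$ are at most $e^{-Nn}$. Let $F_a=(Q_a^l)^{[n]}$, and define a continuous function on $\overline Y_k^{\on{an}}$ by
\[
\psi=\max\Big(-N,\ \frac1n\log\max_a\|F_a\|_0\Big).
\]
We have $|F_a|\leq1$ on $Y(1)$. So the coefficients of the characteristic polynomial of $F_a$ over $\bP^d$ have Gauss norm at most $1$, and therefore $\|F_a\|_0\leq1$ everywhere. Thus $-N\leq\psi\leq0$. On $Y(1)$, we have $\psi\geq-1$ wherever $|Q|\geq c$, and $\psi=-N$ wherever $|Q|\leq c^{2N}$.

The metric $\|\cdot\|_0e^{-\psi}$ at $v$ is semipositive, because it is defined by a weighted maximum of sections of $\mL^n$ without common zero. Hence so is the convex combination $\|\cdot\|_0e^{-t\psi}$. Let $\overline\mL_t$ be obtained from $\overline\mL_0$ by using the latter metric at $v$. Its height function $h_t$ differs from $h\circ\pi$ by $n_vt$ times the average of $\psi$ over the conjugates. By (b),
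\begin{equation}\label{E: upper}
h_t(y_i)\leq H-n_vt\,\delta N .
\end{equation}

Zhang's inequality \cite[Theorem 1.10]{Zh} says that for an ample line bundle with a semipositive adelic metric, the lower limit of the heights of a generic sequence is at least the normalized height of the variety. Together with the formula for a change of metric \cite{CL}, it gives
\begin{equation}\label{E: lower}
\liminf_ih_t(y_i)\geq\frac{\overline\mL_t^{d+1}}{[F:\bQ](d+1)\deg\mL}=n_vt\int\psi\,d\nu,
\end{equation}
where $\nu$ is the probability measure
\[
\nu=\frac1{(d+1)\deg\mL}\sum_{j=0}^dc_1(\overline\mL_t)_v^j\,c_1(\overline\mL_0)_v^{d-j}.
\]
Mixed measures of semipositive metrics are positive and multilinear, so $\nu\geq(1-t)^d\mu_Y\geq(1-\delta/4)\mu_Y$. By (a), the set where $\psi\geq-1$ has $\nu$-measure at least $1-\delta/2$. Hence $\int\psi\,d\nu\geq-1-\delta N/2$. Now \eqref{E: upper} and \eqref{E: lower} give $H\geq n_vt(\delta N/2-1)$, contrary to the choice of $N$.
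\end{proof}

\subsection{Proof of Theorem \ref{T: general}}
We will verify condition (a) by means of the following lemma. Its proof is a variant of Furstenberg's argument on invariant measures on projective spaces.

\begin{lem}\label{L: null}
Let $G$ have a small action on the affinoid algebra $R$, let $J$ be a $G$-stable ideal, and let $x\in M(\bQ_p)$. Let $\lambda:J\to\bQ_p$ be a continuous linear form with $\lambda(fe)=f(x)\lambda(e)$ for $f\in R$ and $e\in J$. For an ideal $I\subset J$, put $Z(I)=\{g\in G\mid\lambda(gI)=0\}$. Then $Z(I)$ either equals $G$ or has Haar measure zero.
\end{lem}
\begin{proof}
The sets $Z(I)$ are closed, and $Z(gI)=Z(I)g^{-1}$. Suppose that $Z(I)$ has positive measure. As $R$ is noetherian, we may enlarge $I$ so that it is maximal among the ideals in $J$ with this property. Then all its translates are maximal too. If $gI\neq g'I$, their sum strictly contains one of them, so $Z(gI)\cap Z(g'I)=Z(gI+g'I)$ has measure zero. Since the sets $Z(gI)$ all have the same positive measure, $I$ has only finitely many translates. By Lemma \ref{L: flow} it is $G$-stable, and so $Z(I)=G$.
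\end{proof}

Call an embedding of $F(b_i)$ \emph{bad} if $T_{x_i}$ does not satisfy $(\mathrm S_d)$ there. Suppose that the theorem is false. We will pass to subsequences freely.

\medskip
\noindent\emph{Step 1: choice of a chart.}
We may replace $F$ by a finite extension and $\tilde B$ by a connected component. This replaces $G$ by an open subgroup, which does not change $I_x$ or $T_x$, by Lemma \ref{L: flow}. So we assume that each place of $F$ above $p$ extends uniquely to $F(\mu_{p^\infty})$. There are a place $v\mid p$ and a number $\delta>0$ such that, for all $i$, a proportion at least $2(d+1)\delta$ of the conjugates of $b_i$ over $k=F_v$ are bad.

Shrink $B$ so that there is a finite \'etale map $t=(t_1,\dots,t_d)$ from $B$ onto a principal open subset $\{D\neq0\}$ of $\bA^d$. Choose also a finite surjective map $\pi:B\to\bA^d$. The heights $h(\pi(b_i))$ are bounded, so the proportion of conjugates of $b_i$ with $|\pi|>p^n$ is $O(1/n)$, uniformly in $i$. After multiplying $\pi$ by a power of $p$, we may therefore assume that a proportion at least $(d+1)\delta$ of the conjugates of $b_i$ are bad and lie in $B(1)$. Let $H$ bound $h(\pi(b_i))$, and take $r$ and $N$ from Proposition \ref{P: height}.

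The space $B_k^{\on{an}}$ is path connected, and each of its compact subsets lies in one of the affinoids $\{|t|\leq p^n,\ |D(t)|\geq p^{-n}\}$. So for large $n$, a single connected component $U=\on{Sp}A$ of this affinoid contains $B(r)$. The functions $T_a=1+p^{n+1}t_a$ make $U$ finite \'etale over a rational subset of $\bT^d$, so they give a toric chart. We apply Section \ref{S: Sen} to $U$ and the pullback of $\tilde B$.

The tower that defines $S$ is algebraic. Indeed, let $B^\circ\subset B$ be the open subset on which all $T_a$ are invertible. Adjoining to $\tilde B|_{B^\circ}$ all $p$-power roots of unity and of the $T_a$ gives a $G\times\Ga$-torsor $\tilde B_\infty\to B^\circ$, whose restriction to $U$ is this tower. We may assume $b_i\in B^\circ$, and we lift $y_i$ to $\tilde y_i\in\tilde B_\infty(\overline F)$.

Let $\theta:\overline F\to\bar k$ be an $F$-embedding that carries $b_i$ into $U$. Then $\theta\tilde y_i$ is a point $S\to C$, and Theorem \ref{T: Sen}(iii) applies to it and $x_i$. In particular $\rk(\theta\tilde y_i,x_i)\in\{0,\dots,d\}$. By Theorem \ref{T: Sen}(i), this rank depends only on the conjugate $\theta b_i$, because $G_{b_i}$ fixes $x_i$. So there is an integer $j$ such that, for all $i$, a proportion at least $\delta$ of the conjugates $\theta b_i$ satisfy
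\begin{equation}\label{E: conj}
\theta b_i\text{ is bad},\qquad\theta b_i\in B(1),\qquad\rk(\theta\tilde y_i,x_i)=j-1 .
\end{equation}

\medskip
\noindent\emph{Step 2: functions that are small at these conjugates.}
Let $z$ be one of the finitely many points of $B(1)$ above the Gauss point, and let $\tilde z\in\mM(S)$ lie above $z$. The ring $A$ is a domain of dimension $d$, and the residue field of $\mH(z)$ has transcendence degree $d$ over that of $k$. So $A\to\mH(z)$ is injective. By Theorem \ref{T: Sen}(ii), the $G$-stable ideal
\[
J=\sum_{g\in G}gJ_j(\tilde z)
\]
is the same for all such $\tilde z$, and $\Phi_j$ has entries in $J\ho S$. By \eqref{E: conj} and Theorem \ref{T: Sen}(iii), $\Phi_j$ does not vanish at $(\theta\tilde y_i,gx_i)$ for some $g$. Hence $J\not\subset\fm_{x_i}$.

Let $e_1,\dots,e_l$ generate $J$. We may assume that $|e_1(x_i)|$ is the largest of the $|e_a(x_i)|$ for all $i$; it is nonzero. By compactness of $M(\bQ_p)$ and of $\bZ_p$, we may also assume that $x_i$ converges to a point $x$ and that the ratios $e_a(x_i)/e_1(x_i)$ converge. Consider the linear forms
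\[
\lambda_i:J\to\bQ_p,\qquad\lambda_i(e)=e(x_i)/e_1(x_i).
\]
The surjection $R^l\to J$ is open, and $\ev_{x_i}\to\ev_x$ in the operator norm. So the $\lambda_i$ converge in the operator norm to a form $\lambda$ as in Lemma \ref{L: null}, with $\lambda(e_1)=1$.

Thus the tuples $P_i=(\lambda_i\ho1)(\Phi_j)$ of elements of $S$ converge uniformly to $P=(\lambda\ho1)(\Phi_j)$. After multiplying all of them by one power of $p$, we have $|P|\leq1$. By construction, $P_i$ vanishes at $\theta\tilde y_i$ whenever \eqref{E: conj} holds.

\medskip
\noindent\emph{Step 3: these functions are not small at most Shilov points.}
Fix one $\tilde z$ above each $z$. By Theorem \ref{T: Sen}(i), $P$ vanishes at $\tilde z\cdot(g,\sigma)$ if and only if $\lambda(g^{-1}J_j(\tilde z))=0$. This does not hold for all $g$, since $\lambda(J)\neq0$. By Lemma \ref{L: null} it holds only on a closed set of measure zero. So there are compact sets $\Omega_z\subset G$ of measure at least $1-\delta/4$, and a constant $0<c<1$, such that
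\begin{equation}\label{E: large}
|P|\geq c\quad\text{on }\tilde z\cdot(\Omega_z\times\Ga)\text{ for every }z .
\end{equation}

\medskip
\noindent\emph{Step 4: passage to a finite level.}
By the definition of $S$, there are an open normal subgroup of $G\times\Ga$ and a tuple $Q$ of functions on the corresponding finite cover of $U$ such that $|Q-P|\leq c^{2N}<c$. Consider the normalization of $B$ in the corresponding finite cover of $B^\circ$. We may assume that the images of all $\tilde y_i$ lie in one connected component $Y$ of it. They form a generic sequence in $Y$. The tuple $Q$ is defined on $Y(r)$ and satisfies $|Q|\leq1$.

For large $i$ we have $|Q-P_i|\leq c^{2N}$. The conjugates of the image of $\tilde y_i$ in $Y$ are equally distributed over those of $b_i$. So Step 2 gives condition (b) of Proposition \ref{P: height}.

Let $\Pi\subset G\times\Ga$ be the stabilizer of $Y$. It surjects onto $G$, because $\tilde B$ is connected. It acts transitively on the fiber of $Y$ above each $z$, so $\mu_Y$ is uniform on this fiber. The points of $\mM(S)$ above the fiber form a set $\tilde z\cdot\gamma_z\Pi$, and the Haar measure of the coset $\gamma_z\Pi$ projects to that of $G$. So \eqref{E: large} gives condition (a).

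This contradicts Proposition \ref{P: height}, and Theorem \ref{T: general} is proved.

\section{Applications}\label{S: app}
\subsection{Arithmetic local systems in families}
We need one consequence of purity.

\begin{lem}\label{L: weight}
Let $X_0$ be a smooth geometrically connected variety over a number field $F$. Let $\bL$ be an $E$-local system on $X_0$ that is absolutely irreducible on $X_{0,\overline F}$. Let $T\subset H^1(X_{0,\overline F},\End\bL)$ be a nonzero $\bQ_p$-subspace stable under $\Gal(\overline F/F)$. Then the trace of the Sen operator of $T$ is a negative integer for at least half of the embeddings $F\to\Qbar_p$.
\end{lem}
\begin{proof}
We may enlarge $F$. By the Lefschetz theorem there is a smooth curve in $X_0$ whose geometric fundamental group surjects onto that of $X_0$. Restriction to it is injective on $H^1$, so we may assume that $X_0$ is a curve.

At each place above $p$, the local system $\bL$ becomes de Rham after a twist by a character \cite[Theorem 1]{Pe}, so $\End\bL$ is de Rham. The cohomology of a de Rham local system on a smooth algebraic variety is de Rham \cite[Theorem 1.1]{DLLZ}. Hence $\det T$ is de Rham above $p$, and it comes from an algebraic Hecke character \cite[Chapter III]{Se}. Let $w$ be its weight.

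At almost all primes $\End\bL$ specializes to a tame lisse sheaf on the reduction of $X_0$, with the same $H^1$. This sheaf is the endomorphism sheaf of a geometrically irreducible Weil sheaf (see \cite{Li} or \cite[Theorem 2]{Pe}). It is therefore pure of weight $0$ \cite[Th\'eor\`eme VII.6]{La}, and its $H^1$ has weights at least $1$ \cite[3.3.5]{De1}. So $w\geq\dim T>0$.

Identify $\Qbar_p$ with $\bC$. The Sen weights $n_\theta\in\bZ$ of $\det T$ at the embeddings $\theta$ satisfy $n_\theta+n_{\bar\theta}=-w$. So at least one of $n_\theta$ and $n_{\bar\theta}$ is negative.
\end{proof}

\begin{thm}\label{T: generic}
In the situation of Theorem \ref{T: main}, assume that $B$ is irreducible. There are a dominant \'etale map $B'\to B$ and finitely many arithmetic $E$-local systems $\bL_1,\dots,\bL_n$ of rank $r$ on $X\times_BB'$ with the following property. Call $b\in B(\Qbar)$ exceptional if $X_b$ carries an absolutely irreducible arithmetic $E$-local system of rank $r$ that is not the restriction of any $\bL_a$ to a fiber above $b$. Then for every $H$, the exceptional points of height at most $H$ are not Zariski dense.
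\end{thm}
\begin{proof}
We may replace $B$ by any irreducible variety \'etale over it. So we assume that $B$ is smooth, that $X$ is the complement of a relative normal crossings divisor in a smooth projective family, and that $X\to B$ has a section. Choose models of all these over a number field $F$. Let $\Delta$ be the fundamental group of a geometric fiber, which is topologically finitely generated. Then $\pi_1(X)=\Delta\rtimes\pi_1(B)$ \cite[XIII, \S4]{SGA}.

We first construct an affinoid local system. Let $\varpi$ be a uniformizer of $E$. There are finitely many continuous $r$-dimensional pseudocharacters of $\Delta$ with values in $\mO_E/\varpi$, where pseudocharacters are understood as determinants in the sense of \cite{Ch}. Each has a universal deformation ring over $\mO_E$, which is complete, local and noetherian \cite[\S3]{Ch}. Let $\mR$ be the product of these rings, let $\mathfrak r$ be its Jacobson radical, and let $\mR^+$ be the $p$-adic completion of the subring $\mR[\mathfrak r/\varpi]$ of $\mR[1/p]$. Then $\mR^+$ is topologically of finite type, and its $\mO_E$-points are the continuous $r$-dimensional pseudocharacters of $\Delta$ with values in $E$.

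The group $\pi_1(B)$ acts on $\mR$ and $\mR^+$. The universal pseudocharacter modulo $\mathfrak r^m$ factors through the quotient of $\Delta$ by an open characteristic subgroup. So an open subgroup of $\pi_1(B)$ acts trivially on $\mR/\mathfrak r^m$, and hence on $\mR^+/\varpi^{m-1}$. Let $M=\on{Sp}R$ be the generic fiber of the Weil restriction of $\on{Spf}\mR^+$ from $\mO_E$ to $\bZ_p$. The induced action on $R$ is continuous for the operator norm. After replacing $B$ by a finite \'etale cover and enlarging $F$, it is small. Let $G$ be the image of $\pi_1(B)$.

An absolutely irreducible representation $\rho:\Delta\to\on{GL}_r(E)$ is determined by the corresponding point $x\in M(\bQ_p)$. Its deformations are the same as those of its pseudocharacter \cite[Theorem 2.22]{Ch}. So the tangent space of $M$ at $x$ is $H^1(\Delta,\End\rho)$, equivariantly for the stabilizer of $x$.

Suppose that such a point $x$ is fixed by $G$. By Schur's lemma, the action of $\pi_1(B)$ on $\Delta$ is then induced on $\rho$ by a continuous homomorphism $\pi_1(B)\to\on{PGL}_r(E)$. This lifts to $\on{SL}_r(E)$ on an open subgroup. So $\rho$ extends to a local system $\bL_x$ on the pullback of $X$ to a finite \'etale cover of the $F$-variety $B$. Apply Lemma \ref{L: weight} to a closed fiber. It shows that $G$ fixes no nonzero vector of $H^1(\Delta,\End\rho)$. So $x$ is an isolated point of the affinoid $M^G$, and there are only finitely many such $x$. We take the corresponding $\bL_x$ for $\bL_1,\dots,\bL_n$, over a common cover $B'$.

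An absolutely irreducible arithmetic local system on the fiber above $b$ defines a Tate point $(y,x)$ above $b$. If $x$ is fixed by $G$, the local system is a restriction of $\bL_x$. This is always the case if $B$ is a point, by Lemma \ref{L: flow}. So let $d=\dim B\geq1$, and suppose that the theorem fails. Then there are Tate points $(y_i,x_i)$ above a generic sequence $(b_i)$ of bounded height, where each $x_i$ comes from an absolutely irreducible arithmetic local system and is not fixed by $G$.

By Theorem \ref{T: general}, for large $i$ the Sen operator of $T_{x_i}$ has non-negative integral trace at more than half of the embeddings of $F(b_i)$. By Lemma \ref{L: weight} this forces $T_{x_i}=0$. So $x_i$ is an isolated point of $\on{Spec}R/I_{x_i}$, and so are all its translates. A noetherian scheme has finitely many isolated points, so the orbit of $x_i$ is finite. By Lemma \ref{L: flow}, $x_i$ is fixed by $G$. This is a contradiction.
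\end{proof}

\begin{proof}[Proof of Theorem \ref{T: main}]
Apply Theorem \ref{T: generic} to each irreducible component of $B$. The exceptional points of height at most $H$ lie in a closed subset of smaller dimension, and we repeat the argument on this subset. The process ends after finitely many steps. We take the disjoint union of the resulting bases, with one copy for each local system.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C: curves}]
A semisimple $E$-local system of rank $r$ splits into absolutely irreducible ones over an extension of $E$ of degree bounded in terms of $r$. There are finitely many such extensions; let $E'$ be their compositum. The constituents of an arithmetic local system have finite Galois orbits, so they are arithmetic, by the argument with Schur's lemma above.

Apply Theorem \ref{T: generic}, with coefficients $E'$ and in each rank at most $r$, to the universal punctured curve over a connected fine moduli space that is finite \'etale over $\mM_{g,n}$. Fix an embedding $E'\to\bC$. The restriction of each $\bL_a$ to a fiber is then a complex representation of the surface group whose conjugacy class has finite orbit under the mapping class group. Such a representation has finite image when its rank is less than $\sqrt{g+1}$ \cite[Theorem 1.2.1]{LL}. So it suffices to remove from $\mM_{g,n}$ the closure of the image of the exceptional points that lie above points of height at most $H$.
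\end{proof}

\subsection{Galois images of stalks}
\begin{proof}[Proof of Theorem \ref{T: ZP}]
If $d=0$, then $\fg_b=\fg$. Let $d\geq1$. We may pass to a finite \'etale cover of $B$ and enlarge $F$. Let $G$ be the image of $\pi_1(B)$, and choose a $G$-stable lattice in $\fg$. The $\bQ_p$-points of the Grassmannians of $\fg$ are covered by finitely many disjoint closed polydiscs of radius $|p|$, one for each point modulo $p$. Let $M$ be their union. A sufficiently small open subgroup of $G$ has a small action on $M$, so we may assume that $M$ is an affinoid local system.

The subspace $\fg_b$ defines a Tate point $x$ above $b$. Let $\fn\subset\fg$ be the normalizer of $\fg_b$. Differentiating the orbit map gives a $G_b$-equivariant injection $\fg/\fn\to T_x$. So $\fg/\fn$ satisfies $(\mathrm S_d)$ wherever $T_x$ does. On $\fn/\fg_b$ the Lie algebra $\fg_b$ acts trivially, so $G_b$ acts through a finite quotient and the Sen operator is zero. The theorem now follows from Theorem \ref{T: general}.
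\end{proof}

\end{document}
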